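\documentclass[10pt, a4paper]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
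\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}

\begin{document}

\title{Constructing arithmetic subgroups of linear algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\subset\GL_n(\C)$ be a connected algebraic group defined over $\Q$, whose
Lie algebra is spanned by integral matrices with entries at most $H$. We show
that $G(\Z)$ is generated by elements that can be written down with a number of
digits polynomial in $n$ and $\log H$: as matrices if the radical of $G$ is
unipotent, and as power products of matrices in general. We describe an
algorithm that finds generators in time $H^{n^{O(1)}}$, and that solves the
orbit problem of Grunewald and Segal in exponential time. We also show that the
orbit problem for any fixed representation, and the simultaneous conjugacy
problem in $\GL_n(\Z)$ with $n$ variable, lie in $\mathsf{NP}$.
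\end{abstract}

\maketitle

\section{Introduction}

Let $G\subset \GL_n(\C)$, with $n\geq 2$, be a connected algebraic group defined
over $\Q$. We write $G(\Z)$ for the arithmetic group $G\cap \GL_n(\Z)$, and
define $G(\R)$ likewise. Up to finite index, the groups of this kind include the
unit groups of orders and the automorphism groups of integral forms and tensors.
Borel and Harish-Chandra (\cite{bhc}) proved that $G(\Z)$ is finitely generated.
Here we ask how large the generators have to be, and how long it takes to find
them. We measure $G$ by a number $H\geq 2$ such that its Lie algebra is spanned
by integral matrices with entries at most $H$ in absolute value. So $G$ is
specified by $(n\log H)^{O(1)}$ digits.

Grunewald and Segal (\cite{gs}) showed that generators of $G(\Z)$ can be
computed. They also solved the \emph{orbit problem}, which is to decide whether
two vectors of a representation of $G$ lie in the same $G(\Z)$-orbit. They gave
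no bound for the running time of either algorithm, and we know of none in the
later literature; for the case of tensors see \cite{gqss}. Practical methods
have been found for special classes of groups: by de Graaf and Pavan
(\cite{dgp}) for unipotent groups, in \cite{dfg} for solvable groups (up to
finite index), and in \cite{bcns} for unit groups of orders. In \cite{bhj} the
conjugacy problem in $\GL_n(\Z)$ is reduced to standard problems on number
fields.

The size of generators has also been bounded in special cases. Chinburg and
Stover (\cite{cs}) treated $S$-unit groups of division algebras, and pointed out
the problem of extending such bounds to general algebraic groups. Li and
Margulis (\cite{lm}) obtained a bound for orthogonal groups that is polynomial
in $H$ for each $n\geq 3$; see also \cite{calderon}, \cite{chuli}. The closest
work to ours is that of Mohammadi, Salehi Golsefidy and Thilmany (\cite{mst}).
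For groups whose radical is unipotent they bound the size of a lift of a point of
the arithmetic quotient by a polynomial in the volume and the heights involved.
The exponents and constants there are unspecified functions of $n$.

In this paper we treat all connected groups, with bounds that are uniform in
$n$. We prove the following results, in which $c$ is an absolute constant.
\begin{enumerate}
\item If the radical of $G$ is unipotent, for instance if $G$ is semisimple,
then $G(\Z)$ is generated by its elements with entries at most $H^{n^c}$. For
arbitrary $G$ it is generated by elements
$a_0a_1^2a_2^4\cdots a_m^{2^m}\beta$, where $m\leq n^c\log H$ and the $a_j$ and
$\beta$ are rational matrices of height at most $H^{n^c}$
(Theorem \ref{thm:gens}).
\item The unit group of the integral group ring of a finite group of order $n$
is generated by units whose coefficients have at most $n^c$ digits
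(Corollary \ref{cor:units}).
\item Generators of $G(\Z)$ can be computed deterministically in time $H^{n^c}$.
For the action on a space of tensors, the orbit problem can be solved, and
generators of stabilizers can be found, in exponential time
(Theorem \ref{thm:alg}). In particular, isomorphism of tensors over $\Z$, and of
rings with additive group $\Z^n$, is decidable in exponential time.
\item For every fixed group and representation the orbit problem is in
$\mathsf{NP}$. So is the simultaneous conjugacy problem in $\GL_n(\Z)$, with $n$
part of the input (Theorem \ref{thm:np}).
\end{enumerate}
We do not claim that our algorithm is practical, and we have not computed $c$.
However, already for $n=4$ the number of generators needed can exceed $H/6$. So
an algorithm for the general problem cannot run in less than exponential time.

The idea of the proof is as follows. We write $G=TSU$ with $T$ a torus, $S$
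semisimple and $U$ unipotent. The main work concerns $S$. An argument with
algebraic integers shows that the thick part of $S(\R)/S(\Z)$ is covered by
$H^{n^{O(1)}}$ balls of radius $1$. The known bounds towards the Ramanujan
conjecture give a spectral gap of size $n^{-O(1)}$. Hence any two thick points
are at distance $n^{O(1)}\log H$; this use of the spectral gap is taken from
\cite{gm}, \cite{bs}, \cite{lm}, \cite{mst}. To get generators we need the thick
part of the symmetric space to be connected. For this we adapt arguments of
Kazhdan and Margulis (\cite{kazmar}) and of Gelander (\cite{gelander}). We apply
them to the integral points of the Lie algebra, where the Margulis constant can
be replaced by $1$. The same argument gives a way of climbing out of the cusps,
on which the algorithm rests. Large generators come only from $T$, and we write
them as power products, as is done for units in number fields
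(cf.\ \cite{lagarias}, \cite{thiel}). Throughout we have to avoid recursions in
which the number of digits is multiplied at every step.

In Section \ref{sect:levi} we bound the decomposition $G=TSU$. Section
\ref{sect:exa} has two examples that explain the form of the results. Section
\ref{sect:cover} contains the covering argument, which is applied to tori in
Section \ref{sect:tori} and to semisimple groups in Section \ref{sect:ss}. In
Section \ref{sect:gens} we obtain the bounds for generators. The algorithm is
described in Section \ref{sect:main}, and the last section deals with
certificates for the orbit problem.

\section{The Levi decomposition}\label{sect:levi}

We start with some conventions. The letter $P$ stands for a number $H^{n^c}$,
where $c$ is an absolute constant that may change from one occurrence to the
next. The constant in a conclusion may depend on those in the hypotheses. Thus
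a product of $n^{O(1)}$ numbers $\leq P$ is again $\leq P$, and
$n^{O(1)}\log P$ is again of the form $\log P$.

We write $\|x\|$ for the Frobenius norm of a matrix, and
$|g|=\max(\|g\|,\|g^{-1}\|)$. An invertible matrix $g$ is \emph{bounded} if
$|g|\leq P$. The \emph{height} of a rational matrix $x$, with least common
denominator $d$, is the maximum of $d$ and the absolute values of the entries of
$dx$. A rational matrix or vector is \emph{small} if its height is $\leq P$, and
a rational subspace is \emph{small} if it has a basis of small vectors. The
\emph{minimum} of a lattice is the least length of a nonzero vector in it. In
spaces of dimension $n^{O(1)}$ we freely use the following standard facts.
\begin{enumerate}
\item[(a)] Sums and intersections of two small subspaces are small. A small
linear map has small kernel and image, and a small right inverse on its image.
The integral points of a small subspace have a small $\Z$-basis.
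\item[(b)] A nonzero polynomial function of degree $n^{O(1)}$ on a small subspace
is nonzero at some small integral point.
\item[(c)] A nonzero algebraic integer of degree $n^{O(1)}$, all of whose
conjugates have absolute value $\leq P$, has absolute value $\geq 1/P$.
\item[(d)] A lattice of covolume $\leq P$ and minimum $\geq 1/P$ has a basis of
vectors of length $\leq P$.
\end{enumerate}
The Lie algebras $\g,\fs,\ldots$ of $G,S,\ldots$ are taken over $\Q$. We write
$\g_\Z$ for the set of integral matrices in $\g$, and $\g_\R$, $\g_\C$ for the
real and complex spans. By assumption $\g$ is small.

\begin{lemma}\label{lem:proj}
Let $x$ be a small $n\times n$ matrix. The projections onto its generalized
eigenspaces have norm $\leq P$. Every sum of distinct projections that is
rational is small, and so is the semisimple part of $x$.
\end{lemma}

\begin{proof}
We may assume that $x$ is integral. Let $\lambda_i$ be its distinct eigenvalues;
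then $|\lambda_i|\leq P$. The $i$-th projection is $\pi_i=1-(1-p_i^n)^n$, where
$p_i=\prod_{j\neq i}(x-\lambda_j)/(\lambda_i-\lambda_j)$. The number
$D=\prod_{i\neq j}(\lambda_i-\lambda_j)$ is a nonzero integer with $|D|\leq P$.
So $|\lambda_i-\lambda_j|\geq 1/P$ and $\|\pi_i\|\leq P$, and the entries of
$D^{n^2}\pi_i$ are algebraic integers. As the semisimple part is
$\sum\lambda_i\pi_i$, the lemma follows.
\end{proof}

Effective forms of Levi's theorem can be found in \cite{gikr} and \cite{mst}. We
need a bound of the particular shape $H^{n^c}$, so we include a proof.

\begin{proposition}\label{prop:levi}
Let $U$ be the unipotent radical of $G$. There are a connected semisimple
subgroup $S$ and a torus $T$ commuting with $S$, both defined over $\Q$, such
that $G=TS\ltimes U$ and $\fs$, $\ft$, $\fu$ are small.
\end{proposition}

\begin{proof}
The associative algebra $A$ generated by $1$ and $\g$ is spanned by products of
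at most $n^2$ basis elements of $\g$, so it is small. The ideal $\fu$ is the
intersection of $\g$ with the radical of $A$, that is,
$\fu=\{x\in\g\mid \tr(xA)=0\}$. So $\fu$ is small. Let
$\fu=\fu_1\supset\cdots\supset\fu_n=0$ be its lower central series, whose terms
are spanned by iterated brackets of basis elements, and set
$\fu_0=[\g,\g]+\fu$. All $\fu_j$ are small, $[\fu_a,\fu_b]\subset\fu_{a+b}$, and
$\fu_0/\fu_1$ is semisimple. Choose small complements $E_j$ to $\fu_{j+1}$ in
$\fu_j$, and let $p_j:\fu_0\to E_j$ be the projections.

We look for linear maps $\varphi_j:\fu_0/\fu_1\to E_j$ whose sum is a
homomorphism, $\varphi_0$ being the natural isomorphism. For $j\geq1$ this
requires
$$\varphi_j[x,y]-p_j[\varphi_0x,\varphi_jy]-p_j[\varphi_jx,\varphi_0y]
=\sum_{a,b<j,\ a+b\leq j}p_j[\varphi_ax,\varphi_by].$$
If the earlier equations hold, then $\varphi_0+\cdots+\varphi_{j-1}$ gives a
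homomorphism to $\fu_0/\fu_j$. By Levi's theorem it lifts to $\fu_0/\fu_{j+1}$,
so the $j$-th equation has a solution. Its left hand side is a small linear map
applied to $\varphi_j$, and this map does not depend on
$\varphi_1,\ldots,\varphi_{j-1}$. Using a small right inverse we get a solution
$\varphi_j=\sum B_{jab}(\varphi_a,\varphi_b)$, where the $B_{jab}$ are small
bilinear maps fixed in advance, and the sum is over the same range. Take small
bases in which $\varphi_0$ is the identity matrix. For a suitable integer
$D\leq P$, induction on $j\geq 1$ now shows that $D^{2j-1}\varphi_j$ is integral
and $\|\varphi_j\|\leq D^{2j-1}$. Hence the image $\fs$ of $\sum\varphi_j$ is
small. It is the Lie algebra of a connected semisimple subgroup $S$.

The centralizer $\mathfrak c$ of $\fs$ in $\g$ is small. By complete
reducibility it maps onto the centre of $\g/\fu$. So it is the Lie algebra of a
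connected solvable group. By (b) it has a small regular element, and hence a
small Cartan subalgebra. This is the Lie algebra of the direct product of a
maximal torus $T$ of the solvable group and a unipotent group
(\cite{borel}, \S 12). So $\ft$ is spanned by the semisimple parts of the
elements of a small basis, and is small by Lemma \ref{lem:proj}. The group $TS$
is reductive and maps onto $G/U$, whence $G=TS\ltimes U$.
\end{proof}

We fix $S$ and $T$. Let $F$ be the commutative semisimple algebra generated by
$1$ and $\ft$. Let $\chi_1,\ldots,\chi_r$ be the homomorphisms $F\to\C$, and
$\pi_1,\ldots,\pi_r$ the corresponding projections of $\C^n$. By (b) we have
$F=\Q[\xi]$ for a small $\xi\in\ft_\Z$. So $\|\pi_i\|\leq P$, and the primitive
idempotents $e_i$ of $F$ are small.

The next result is a quantitative version of a theorem of Mostow
(\cite{mostow}).

\begin{proposition}\label{prop:mostow}
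There is a Euclidean norm on $\R^n$, within a factor $P$ of the standard one,
for which $\fs_\R$ and $\ft_\R$ are closed under taking adjoints.
\end{proposition}

\begin{proof}
By (b) there is a small regular semisimple $x\in\fs_\Z$ such that the roots
$\alpha$, with respect to its centralizer, take distinct values at $x$. Cramer's
rule, applied to $\ad x-\alpha(x)$, gives a root vector $x_\alpha$ whose entries
lie in $\Z[\alpha(x)]$ and have all conjugates $\leq P$ in absolute value. The
number $c_\alpha=\alpha([x_\alpha,x_{-\alpha}])$ is nonzero, lies in
$\Q(\alpha(x))$, and is an eigenvalue of $\ad[x_\alpha,x_{-\alpha}]$. So
$|c_\alpha|\geq 1/P$ by (c). The nilpotent matrices $x_\alpha$ and
$2x_{-\alpha}/c_\alpha$ therefore have norm $\leq P$, and they define a
homomorphism $\iota_\alpha:\SL_2(\C)\to S$. Each element of $\mathrm{SU}(2)$ is
a product of $O(1)$ elementary matrices with entries $O(1)$. Hence the elements
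of $\iota_\alpha(\mathrm{SU}(2))$ are bounded. As $\alpha$ runs over the simple
roots, these groups generate a compact real form $C$ of $S$, and every element
of $C$ is a product of at most $\dim S$ of their elements
(\cite{steinberg}, \S 8). So the elements of $C$ are bounded.

The group $C$ commutes with $C'=\{\sum z_i\pi_i\mid |z_i|=1\}$. Let $q$ be the
average of the standard Hermitian form over $CC'$. It is within a factor $P$ of
the standard form, and $\fs_\C$ is closed under $q$-adjoints. The same is true
of $\ft_\C$, because the $\pi_i$ are self-adjoint and $\ft_\C$ is spanned by
integral combinations of them (the cocharacters of $T$). The complex conjugate
form $\bar q$ has the same properties. Write $\bar q(v,w)=q(Jv,w)$, where $J$ is
positive with respect to $q$. If $y^*$ is the $q$-adjoint of $y$, then its
$\bar q$-adjoint is $J^{-1}y^*J$. So $J$ normalizes $\fs_\C$ and $\ft_\C$. Since
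$\Ad J$ is diagonalizable with positive eigenvalues, so does $J^{1/2}$. Hence
the form $q(J^{1/2}v,w)$ has the same properties as well. It is the geometric
mean of $q$ and $\bar q$, and is therefore real.
\end{proof}

In Sections \ref{sect:cover}--\ref{sect:gens}, norms, adjoints and orthogonality
refer to this Euclidean structure, unless stated otherwise. This does not affect
the meaning of ``bounded''. Let $S^+$ be the identity component of $S(\R)$, and
$K_0$ the group of orthogonal elements of $(TS)(\R)$. Let $\fa\subset\ft_\R$ and
$\fp\subset\fs_\R$ be the spaces of self-adjoint elements. By the Cartan
decomposition $(TS)(\R)$ is the direct product of $\exp\fa$ and
$K_0\exp\fp=K_0S^+$. So every $h\in G(\R)$ can be written
\begin{equation}\label{eq:dec}
h=\exp(z)\,k\,\sigma\,u,\qquad z\in\fa,\ k\in K_0,\ \sigma\in S^+,\ u\in U(\R),
\end{equation}
and $h\mapsto z$ is a homomorphism. The last factor is easily dealt with.

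\begin{lemma}\label{lem:unip}
Every $u\in U(\R)$ can be written $u=b\lambda$, where $b\in U(\R)$ is bounded
and $\lambda$ is a product of bounded elements of $U(\Z)$. In particular
$U(\Z)$ is generated by bounded elements.
\end{lemma}

\begin{proof}
Take a small basis $x_1,\ldots,x_d$ of $\fu$ adapted to the lower central
series, and scaled so that the $\exp x_i$ are integral. The groups
$U_i=\exp\langle x_i,\ldots,x_d\rangle_\R$ are normal in $U(\R)$. Every element
of $U_i$ is of the form $\exp(\tau x_i)\,u'\exp(x_i)^l$ with $0\leq\tau<1$,
$u'\in U_{i+1}$ and $l\in\Z$. Applying this for $i=1,\ldots,d$ we get
$b=\exp(\tau_1x_1)\cdots\exp(\tau_dx_d)$ with $0\leq\tau_i<1$, which is bounded.
\end{proof}

\section{Two examples}\label{sect:exa}

Let $p$ be a prime and $d=\mathrm{diag}(p,1)$, and consider
$$G=\left\{\begin{pmatrix} g&0\\0&dgd^{-1}\end{pmatrix}\ \Big|\
g\in\SL_2(\C)\right\}.$$
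Here $n=4$ and we can take $H=p$. The group $G(\Z)$ is isomorphic to
$\Gamma_0(p)$. Its image in $\mathrm{PSL}_2(\Z)$ is a free product of cyclic
groups of Euler characteristic $-(p+1)/6$. By Grushko's theorem it needs more
than $p/6$ generators. So, even for semisimple groups in a fixed dimension,
listing generators takes time exponential in the length of the input. Moreover,
every generating set has an element with an entry of absolute value at least
$p$.

Next let $D=5^{2l+1}$ and
$$G=\left\{\begin{pmatrix} a&Db\\ b&a\end{pmatrix}\ \Big|\ a^2-Db^2=1\right\},$$
so that $n=2$ and $H=D$ (cf.\ \cite{lagarias}). The coefficient of $\sqrt5$ in
$(9+4\sqrt5)^j$ is divisible by exactly the same power of $5$ as $j$. Hence
$G(\Z)$ is generated by $-1$ and the matrix corresponding to
$(9+4\sqrt5)^{5^l}$. The number of digits of that matrix is of the order of
$\sqrt H$. So in the presence of a torus we cannot expect generators with
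polynomially many digits, unless we allow power products.

\section{A covering lemma}\label{sect:cover}

For $Q\geq1$ let $\Omega(Q)$ be the set of all $b\delta$ with $b\in\GL_n(\R)$,
$|b|\leq Q$ and $\delta\in\GL_n(\Z)$. In this section $R$ is one of the groups
$S$ and $T$, and $\fr$ is its Lie algebra. We give a criterion for an element of
$R(\R)$ to lie in $\Omega(P)$, and show that $(R(\R)\cap\Omega(P))/R(\Z)$ is
covered by few balls.

\begin{lemma}\label{lem:thick}
Let $g\in R(\R)$. Suppose that $g$ has determinant $1$ on every $\fr$-stable
subspace of $\Q^n$, and that $\fr$ is spanned by integral matrices $x_i$ with
$\|gx_ig^{-1}\|\leq P$. Then $g\in\Omega(P)$.
\end{lemma}

\begin{proof}
Let $0\neq v\in\Z^n$. The $\fr$-module generated by $v$ has a basis
$w_1,\ldots,w_l$, each member of which is obtained by applying fewer than $n$ of
the $x_i$ to $v$. So $\|gw_j\|\leq P\|gv\|$. In the standard norm we get
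$$1\leq\|w_1\wedge\cdots\wedge w_l\|=\|gw_1\wedge\cdots\wedge gw_l\|
\leq (P\|gv\|)^l.$$
Thus the unimodular lattice $g\Z^n$ has minimum $\geq1/P$, and (d) applies.
\end{proof}

Let $M$ be the lattice of all $l\in\Z^r$ such that $\sum l_i\chi_i$ vanishes on
$\ft$, and put $\chi^l=\prod\chi_i^{l_i}$. As $T$ is a subtorus of the unit
group of $F_\C$, it is defined in that group by the equations $\chi^l=1$,
$l\in M$. Likewise $\ft_\C$ is defined in $F_\C$ by the equations
$\sum l_i\chi_i=0$.

\begin{lemma}\label{lem:M}
The lattice $M$ has a small basis.
\end{lemma}

\begin{proof}
Let $y_j$ be a small integral basis of $\ft$. The vectors $(\chi_i(y_j))_i$ form
a basis of $M^\perp\otimes\C$. Their Pl\"ucker coordinates are algebraic
integers with all conjugates $\leq P$ in absolute value. They form a vector
$\theta p$, where $p$ is the primitive integral Pl\"ucker vector of $M^\perp$.
So $\theta$ is a nonzero algebraic integer, and it has a conjugate of absolute
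value $\geq1$. Hence the coordinates of $p$ are $\leq P$. It follows that
$M^\perp$ is small, and by (a) so is $M$.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $Q\leq P$. The set $R(\R)\cap\Omega(Q)$ can be divided into at most $P$
classes, in such a way that any $g,g'$ in the same class satisfy
$$g'=\exp(z)\,g\,\gamma\quad\text{with } z\in\fr_\R,\ \|z\|\leq1,\
\gamma\in R(\Z).$$
\end{proposition}

\begin{proof}
For each $g$ choose a decomposition $g=b\delta$. Divide the space of matrices
into cubes of side $\eta$, and classify $g$ by the cube that contains $b$. Every
requirement on $\eta$ below is met by a number of the form $1/P$, and then there
are at most $P$ classes. Let $g=b\delta$ and $g'=b'\delta'$ be in the same class.
Put $\epsilon=b'b^{-1}$, $z=\log\epsilon$ and $\gamma=\delta^{-1}\delta'$. Then
$g'=\epsilon g\gamma$ and $\|z\|\leq P\eta$. It suffices to show that
$z\in\fr_\R$.

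The commutant of $\fr$ has a small integral basis. For $y$ in this basis,
$b^{-1}yb=\delta y\delta^{-1}$ is integral, and so is $b'^{-1}yb'$. The two
matrices differ by at most $P\eta$, so they are equal, and $\epsilon$ commutes
with $y$. Let $A$ be the algebra generated by $1$ and $\fr$. As $\Q^n$ is a
semisimple $A$-module, the double centralizer theorem shows that $\epsilon$, and
hence $z$ and $\gamma$, lie in $A_\R$. Below we use that an algebraic integer
equals $1$ if all its conjugates are at distance less than $1$ from $1$.

Suppose that $R=T$, so that $A=F$. Let $l$ belong to a small basis of $M$. The
number $\chi^l(\gamma)$ is an algebraic unit. Its conjugates are of the form
$$\chi^{l'}(\gamma)=\chi^{l'}(\epsilon)^{-1}
=\exp\Big(-\sum l'_i\chi_i(z)\Big),$$
where $l'\in M$ is a permutation of $l$. They are all close to $1$, so
$\chi^l(\gamma)=1$. Since $\sum l_i\chi_i(z)$ is close to $0$, it is $0$. Hence
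$z\in\ft_\R$.

Suppose that $R=S$. Let $\omega$ be the exterior product of a small integral
basis of $\fs$. It is fixed by $\Ad g$, so $\Ad(b^{-1})\omega=\Ad(\delta)\omega$
has integral coordinates. The same holds for $b'$, and corresponding coordinates
differ by at most $P\eta$. So $\epsilon$ fixes $\omega$, and $z$ normalizes
$\fs_\R$. All derivations of $\fs_\R$ are inner, so $z=z_1+z_2$ with
$z_1\in\fs_\R$ and $z_2$ central in $A_\R$. Let $V_i$ be the isotypic components
of the $\fs$-module $\C^n$. The numbers $\det(\gamma|V_i)$ are algebraic
integers, and are permuted by the Galois group of $\overline\Q/\Q$. Since $g$ and
$g'$ have determinant $1$ on $V_i$, we have
$\det(\gamma|V_i)=\exp(-\tr(z|V_i))$. As before we get $\tr(z|V_i)=0$. Now $z_1$
has trace $0$ on $V_i$, and $z_2$ is a scalar on $V_i$. So $z_2=0$.
\end{proof}

\section{Tori}\label{sect:tori}

For $z\in\ft_\R$ we put $\nu(z)=\max_i|\tr(e_iz)|$. Note that $\tr(e_iz)$ is a
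positive integral multiple of the trace of $e_iz$ from the field $e_iF$ to $\Q$
(extended by linearity).

\begin{proposition}\label{prop:torus}
Every $z\in\ft_\R$ can be written $z=z_0+z_1+\cdots+z_l$, where
$\|z_0\|\leq P(1+\nu(z))$, and where for $j\geq1$ we have $\|z_j\|\leq P$,
$\nu(z_j)=0$ and $\exp z_j\in T(\Z)$.
\end{proposition}

\begin{proof}
The linear map $z\mapsto(\tr(e_iz))_i$ is small. After subtracting an element of
norm $\leq P\nu(z)$ we may therefore assume that $\nu(z)=0$. An $\ft$-stable
subspace of $\Q^n$ is a sum of copies of the fields $e_iF$. So, by Lemma
\ref{lem:thick}, all $\exp y$ with $\nu(y)=0$ lie in one set $\Omega(Q)$ with
$Q\leq P$. Let $C\leq P$ be the number of classes in Proposition
\ref{prop:cover}.

Suppose that $\|z\|\geq3C$, and put $y=z/\|z\|$. Two of the elements
$\exp(3jy)$, $0\leq j\leq C$, lie in the same class. This gives an element
$z_1=3jy-z'$ with $1\leq j\leq C$, $\|z'\|\leq1$ and $\exp z_1\in T(\Z)$. The
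determinant of $\exp z_1$ on $e_i\Q^n$ is $\pm1$, so $\nu(z_1)=0$. Also
$\|z-z_1\|\leq\|z\|-2$. We repeat this until the norm is less than $3C$.
\end{proof}

The next lemma is a form of the compact representation of algebraic numbers
(cf.\ \cite{thiel}).

\begin{lemma}\label{lem:compact}
Let $z\in\ft_\R$ with $\|z\|\leq2^m$ and $\nu(z)\leq\log P$. There are
invertible integral matrices $\alpha_0,\ldots,\alpha_m\in F$ such that
$\alpha_j\exp(-2^{-j}z)$ is bounded and $|\det\alpha_j|\leq P$. The matrices
$a_m=\alpha_m$ and $a_j=\alpha_j\alpha_{j+1}^{-2}$, $j<m$, are small, and
$\alpha_0=a_0a_1^2a_2^4\cdots a_m^{2^m}$.
\end{lemma}

\begin{proof}
Put $t=\exp(2^{-j}z)$. The product of the $|\chi(t)|$, over the embeddings
$\chi$ of the field $e_iF$, lies between $1/P$ and $P$. The integral matrices in
$e_iF$ form a lattice with a small basis. By Minkowski's theorem it has a
nonzero element $y_i$ with $|\chi(y_i)|\leq P|\chi(t)|$ for all these $\chi$.
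The norm of $y_i$ is a nonzero integer, so also $|\chi(y_i)|\geq|\chi(t)|/P$.
Since $\|\pi_i\|\leq P$, the matrix $\alpha_j=\sum_iy_i$ has the required
properties. It follows that the $a_j$ are bounded. Moreover $a_m$ and
$\det(\alpha_{j+1})^2a_j$ are integral.
\end{proof}

\section{Semisimple groups}\label{sect:ss}

Put $K=K_0\cap S^+$ and $\Gamma=S(\Z)\cap S^+$. Let $X=K\backslash S^+$ be the
symmetric space, with base point $o$ and with $S^+$ acting on the right. We use
the invariant metric for which $d(o,o\exp z)=\|z\|$ for $z\in\fp$. Then
$d(o,o\exp z)\leq\|z\|$ for all $z\in\fs_\R$, and $\sigma\in S^+$ is bounded if
$d(o,o\sigma)\leq\log P$. The quotient $X/\Gamma$ has finite volume
(\cite{bhc}), and $\mu$ denotes the normalized volume on it. For $p=o\sigma$ we
set
$$\|x\|_p=\|\sigma x\sigma^{-1}\|,\qquad
\sys(p)=\min\{\|x\|_p\mid 0\neq x\in\fs_\Z\}.$$
(If $S$ is trivial we set $\sys=1$.) The goal of the section is Proposition
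\ref{prop:ss}. It is trivial if $S^+$ is compact, so in the proofs we assume
that it is not.

For $z\in\fp$ let $\varrho(z)$ be the largest eigenvalue of $\ad z$ on $\fs_\R$.
On an irreducible submodule of $\C^n$ the eigenvalues of $z$ have sum $0$, and
consecutive ones differ by at most $\varrho(z)$. Hence
\begin{equation}\label{eq:rho}
\|z\|\leq n^2\varrho(z).
\end{equation}

\begin{lemma}\label{lem:flow}
There is a smooth vector field on $X$, of length at most $3n^4$, whose flow
$\phi_\tau$ satisfies
$$\|x\|_{\phi_\tau(p)}\geq\min\big(\tfrac12,\ e^\tau\|x\|_p\big)
\qquad\text{for all } p\in X,\ x\in\fs_\Z,\ \tau\geq0.$$
For $0<\eta\leq\frac12$ the set $X_\eta=\{p\in X\mid\sys(p)\geq\eta\}$ is path
connected.
\end{lemma}

\begin{proof}
Fix $p=o\sigma$, and let $Y$ be the finite set of nonzero $x\in\fs_\Z$ with
$\|x\|_p<1$. The norm is submultiplicative, so long products of elements of $Y$
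are arbitrarily short. Being integral, they vanish. Hence $\sigma Y\sigma^{-1}$
generates a Lie algebra of nilpotent matrices. This lies in the nilradical
$\mathfrak n$ of a minimal parabolic subalgebra of $\fs_\R$ (\cite{bt}, \S 8).
The group $K$ is transitive on these subalgebras. So $\mathfrak n$ is the sum of
the positive root spaces of some maximal abelian subspace of $\fp$. Let $z$ be
the element of that subspace at which all simple roots take the value $2$. Then
$\varrho(z)\leq2n^2$, and $\|z\|\leq2n^4$ by \eqref{eq:rho}. The operator
$\ad z$ is self-adjoint, and its eigenvalues on $\mathfrak n$ are $\geq2$. So for
$x\in Y$ the derivative of $\log\|x\|$ along the curve $o\exp(\tau z)\sigma$, at
$\tau=0$, is at least $2$.

Extend the tangent vector of this curve to a vector field near $p$. On a small
enough neighbourhood its length is at most $3n^4$, the derivative of
$\log\|x\|$ is at least $1$ for $x\in Y$, and all other nonzero $x\in\fs_\Z$
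have norm $>\frac12$. By a partition of unity we get a field on $X$, of length
at most $3n^4$, along which $\log\|x\|$ has derivative $\geq1$ wherever
$0<\|x\|\leq\frac12$. It is complete, and the inequality follows.

Now join two points of $X_\eta$ by a path in $X$. For large $\tau$ the image of
the path under $\phi_\tau$ lies in $X_\eta$. The flow lines that start at the two
points also lie in $X_\eta$.
\end{proof}

\begin{lemma}\label{lem:vol}
If $\sys(p)\geq1/P$, then the ball of radius $1$ about $p$ in $X/\Gamma$ has
measure at least $1/P$.
\end{lemma}

\begin{proof}
First we bound the total volume. Let $u_\tau$ be a unipotent one-parameter
subgroup of $S^+$ with a nontrivial component in every noncompact simple factor.
Let $f$ be the characteristic function of the set of $\sigma\Gamma\in S^+/\Gamma$
such that $\sigma\Z^n$ has minimum less than $\varepsilon$. The ergodic averages
of $f$ along $u_\tau$ converge almost everywhere. By Moore's theorem
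(\cite{moore}) the limit is invariant under the noncompact factors. It is also
invariant under the compact factors, since these lie in $K$ and commute with
$u_\tau$. So the limit is constant, equal to the mean of $f$.

Kleinbock and Margulis (\cite{km}, Theorem 5.2 with Proposition 3.2) prove the
following, for the supremum norm. Suppose that all nonzero vectors in the
exterior powers of a lattice $\Lambda\subset\R^n$ have norm $\geq1/n$. Then, in
any interval $[0,\tau_0]$, the proportion of $\tau$ for which $u_\tau\Lambda$ has
minimum less than $\varepsilon$ is at most $2^{O(n)}\varepsilon^{1/n^2}$. This
applies to $\sigma\Z^n$ for all $\sigma$ near $1$. So the mean of $f$ is at most
$\frac12$ for some $\varepsilon=1/P$. By (d), at least half of $S^+/\Gamma$ lies
in the image of $S^+\cap\Omega(P)$. Let $B=\{\sigma\mid d(o,o\sigma)\leq1\}$. By
Proposition \ref{prop:cover} this half is covered by $P$ sets $Bg\Gamma$. Hence
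$\mathrm{vol}(S^+/\Gamma)\leq P\,\mathrm{vol}(B)$ for a Haar measure on $S^+$.

Now let $p=o\sigma$. The lattice $\sigma\fs_\Z\sigma^{-1}$ has the same covolume
as $\fs_\Z$, so by (d) it has a basis of norm $\leq P$. Lemma \ref{lem:thick}
gives $\sigma=b\delta$ with $b$ bounded and $\delta\in\GL_n(\Z)$. If
$\gamma\in\Gamma$ and $\sigma\gamma\sigma^{-1}\in B^{-1}B$, then
$\delta\gamma\delta^{-1}$ is a bounded integral matrix. There are at most $P$ of
those. So the fibres of $B\sigma\to S^+/\Gamma$ have at most $P$ elements, and
the image has volume at least $\mathrm{vol}(B)/P$.
\end{proof}

The deepest result that we use is the following bound for matrix coefficients.
It rests on the work of Gelbart and Jacquet, Burger and Sarnak, Oh (\cite{oh})
and Clozel (\cite{clozel}). We take it from Gorodnik, Maucourant and Oh.

\begin{theorem}[\cite{gmo}, Theorem 1.11]\label{thm:gmo}
Let $\mathbf G$ be a simply connected, absolutely almost simple group over a
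number field $E$. Let $v$ be an archimedean place with $\mathbf G(E_v)$
noncompact. Let $f\in L^2(\mathbf G(\mathbb A_E)/\mathbf G(E))$ have mean $0$, and
be invariant under a maximal compact subgroup $K_w$ at each archimedean place $w$
and under a compact open subgroup of the finite ad\`ele group. Then there is a
constant $C_f$ such that
$$|\langle gf,f\rangle|\leq C_f\,e^{-\varrho(z)/10}$$
whenever $g\in\mathbf G(E_v)$ has Cartan decomposition $g=k\exp z$, $k\in K_v$.
\end{theorem}

Indeed, the bound in \cite{gmo} is a multiple of a function $\tilde\xi$, whose
factor at $v$ is $\xi_v$ or $\xi_v^{1/2}$. By Lemma 3.3 there, $\xi_v(\exp z)$
is at most a constant times $\exp(-\frac15\sum\alpha(z))$ for $z$ in the positive
chamber. The sum runs over a maximal strongly orthogonal system in the sense of
\cite{oh}, and is therefore at least the value $\varrho(z)$ of the highest root.
The size of $C_f$ will not matter.

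\begin{lemma}\label{lem:gap}
Put $\kappa=1/(10n^2)$. Every compactly supported Lipschitz function $f$ on
$X/\Gamma$ satisfies
$$\int|\nabla f|^2d\mu\geq\kappa^2\Big(\int f^2d\mu-\Big(\int f\,d\mu\Big)^2\Big).$$
\end{lemma}

\begin{proof}
The simply connected cover of $S$ is a product of restrictions of scalars of
groups $\mathbf G_i$ that are simply connected and absolutely almost simple. Its
group of real points is connected. We can choose congruence subgroups $\Gamma_i$
of the $\mathbf G_i$ whose product maps onto a subgroup of finite index in
$\Gamma$. Then $X/\Gamma$ is finitely covered by the Riemannian product of the
corresponding orbifolds $X_i/\Gamma_i$. The inequality passes to products and
to finite quotients with the same constant. So we may assume that there is one
factor, and that it is not a point. We may also assume that $f$ is smooth, and
we subtract its mean. By strong approximation $f$ is then a function as in
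Theorem \ref{thm:gmo}. Let $X_v$ be the factor of $X$ at a noncompact
archimedean place $v$. By \eqref{eq:rho},
$$|\langle gf,f\rangle|\leq C_f\,e^{-\kappa d(o,og)}
\qquad\text{for } g\in\mathbf G(E_v).$$

Let $\Delta_v$ be the Laplacian of $X_v$, and $p_\tau$ its heat kernel based at
$o$. Let $2\rho$ be the sum of the positive restricted roots, with
multiplicities. Its norm satisfies $2|\rho|\geq n^{-2}=10\kappa$, by
\eqref{eq:rho}. The Busemann function $\psi$ on $X_v$ in the direction of
$\rho$, with $\psi(o)=0$, has $|\nabla\psi|=1$ and $\Delta_v\psi=2|\rho|$. So
$e^{-\kappa\psi}$ is a positive eigenfunction of $\Delta_v$, of at most
exponential growth, with eigenvalue $\kappa^2-2\kappa|\rho|\leq-\kappa^2$. As
$\psi\leq d(o,\cdot)$ we obtain
$$\langle e^{\tau\Delta_v}f,f\rangle\leq C_f\int_{X_v}p_\tau\,
e^{-\kappa d(o,\cdot)}\leq C_f\int_{X_v}p_\tau\,e^{-\kappa\psi}
\leq C_f\,e^{-\kappa^2\tau}.$$
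Letting $\tau\to\infty$ we see that the spectral measure of $f$ for $-\Delta_v$
is supported in $[\kappa^2,\infty)$. Hence
$\int|\nabla f|^2d\mu\geq\langle-\Delta_vf,f\rangle\geq\kappa^2\int f^2d\mu$.
\end{proof}

\begin{proposition}\label{prop:ss}
Let $\sigma\in S^+$ with $\sys(o\sigma)\geq1/P$. Then $\sigma=b\lambda$, where
$b\in S^+$ is bounded and $\lambda$ is a product of bounded elements of $\Gamma$.
\end{proposition}

\begin{proof}
Choose $\eta=1/P\leq\frac12$ such that $o$ and $o\sigma$ lie in $X_\eta$. Let
$p\in X_\eta$, and let $B_j$ be the ball of radius $j$ about $p$ in $X/\Gamma$.
Suppose that $\mu(B_{j+1})\leq\frac12$. Then the function
$f=\max(0,1-d(\cdot,B_j))$ has $(\int f)^2\leq\frac12\int f^2$, so that Lemma
\ref{lem:gap} gives
$$\mu(B_{j+1})-\mu(B_j)\geq\tfrac12\kappa^2\mu(B_j).$$
By Lemma \ref{lem:vol} we have $\mu(B_1)\geq1/P$. So $\mu(B_D)>\frac12$ for an
integer $D=O(\kappa^{-2}\log P)$, which is again at most $\log P$. Two sets of
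measure $>\frac12$ intersect. Hence every point of $X_\eta$ is within distance
$2D$ of $o\Gamma$.

By Lemma \ref{lem:flow} there are points $o=p_0,p_1,\ldots,p_l=o\sigma$ of
$X_\eta$ with $d(p_i,p_{i+1})\leq1$. Choose $\gamma_i\in\Gamma$ with
$d(p_i,o\gamma_i)\leq2D$ and $\gamma_0=1$. The elements
$\gamma_{i+1}\gamma_i^{-1}$ and $b=\sigma\gamma_l^{-1}$ move $o$ by at most
$4D+1$, so they are bounded. We take $\lambda=\gamma_l$.
\end{proof}

\section{Generators}\label{sect:gens}

We now put the three factors together. With a view to the orbit problem we do
this for cosets of $G$. Let $G'\subset\GL_n(\C)$ be a second connected group
defined over $\Q$, with small Lie algebra $\g'$ and unipotent radical $U'$. Let
$\pr:\g\to\fs$ be the projection along the radical $\ft+\fu$, multiplied by a
positive integer $\leq P$ so that $\pr(\g_\Z)\subset\fs_\Z$. Define $\pr'$
likewise for $\g'$. If $g\in\GL_n(\R)$ satisfies $g\g'_\R g^{-1}=\g_\R$, then
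$$\Lambda(g)=\pr(g\,\g'_\Z\,g^{-1})$$
is a lattice in $\fs_\R$, because the radical of $\g'_\R$ is defined over $\Q$.
We let $\ell(g)$ be its minimum, with $\ell(g)=1$ if $S$ is trivial. For
$w\in S^+$ we have $\Lambda(wg)=w\Lambda(g)w^{-1}$, and
\begin{equation}\label{eq:ell}
\ell(g)\geq\frac1{P|g|^2},\qquad \ell(wg)\leq P|g|^2 .
\end{equation}
The first inequality holds because $\pr'(g^{-1}yg)$ is a nonzero integral matrix
for $0\neq y\in\Lambda(g)$. The second follows from Minkowski's theorem, since
$\Lambda(g)$ is spanned by vectors of length $\leq P|g|^2$, and $w$ preserves
covolumes.

Now suppose that
\begin{equation}\label{eq:setting}
\gamma\in\GL_n(\Z),\qquad G'=\gamma^{-1}G\gamma,\qquad g\in G(\R)\gamma .
\end{equation}
No bound on $\gamma$ is assumed. Write $g=h\gamma$ and $h=\exp(z)k\sigma u$ as in
\eqref{eq:dec}. Since $\gamma\g'_\Z\gamma^{-1}=\g_\Z$, we get
\begin{equation}\label{eq:sys}
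\Lambda(g)=\Ad(k\sigma)\pr(\g_\Z),\qquad
\sys(o\sigma)\leq\ell(g)\leq P\sys(o\sigma).
\end{equation}

\begin{lemma}\label{lem:nu}
In this situation $\nu(z)\leq n^{O(1)}\log(P|g|)$.
\end{lemma}

\begin{proof}
Put $V_0=\Q^n$, $V_{j+1}=\fu V_j$ and $V_{ij}=e_iV_j+V_{j+1}$. These subspaces
are $G$-stable. They are small, since $V_j$ is spanned by the columns of
products of $j$ basis elements of $\fu$, and $V_n=0$. The nonzero quotients
$V_{ij}/V_{j+1}$ are the isotypic components of $V_j/V_{j+1}$ for the radical of
$\g$. So this family of subspaces depends only on $\g$. It is mapped by
$\gamma^{-1}$ to the corresponding family for $\g'$, whose members are small too.

Let $V$ be in the family. Then $g$ maps $\Z^n\cap\gamma^{-1}V$ onto
$h(\Z^n\cap V)$. Comparing covolumes we find that $|\det(h|V)|$ lies between
$(P|g|^n)^{-1}$ and $P|g|^n$. The lemma follows, as
$\exp\tr(e_iz)=\prod_j|\det(h\,|\,V_{ij}/V_{j+1})|$.
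\end{proof}

Let $\Theta\subset G(\Z)$ be the group generated by the bounded elements of
$S(\Z)$ and of $U(\Z)$, together with the elements $\exp z\in T(\Z)$ for which
$z\in\ft_\R$, $\|z\|\leq P$ and $\nu(z)=0$. The constants here are taken large
enough for the next proof. By Lemma \ref{lem:unip} we have $U(\Z)\subset\Theta$.

\begin{proposition}\label{prop:coset}
Let $\gamma$ and $g$ be as in \eqref{eq:setting}.
\begin{enumerate}
\item[(i)] Let $w\in S^+$ be such that $\ell(wg)\geq1/P$. Then $\Theta\gamma$
contains an element $b\exp(z)wg$, with $b$ bounded, $z\in\ft_\R$ and
$\|z\|\leq P\log(2|g|)$.
\item[(ii)] If $g$ is bounded, then $\Theta\gamma$ contains an element
$\exp(z)b$, with $b$ bounded, $z\in\ft_\R$, $\|z\|\leq P$ and
$\nu(z)\leq\log P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $wg=\exp(y)k\sigma u\gamma$ as in \eqref{eq:dec}. The element $y$ does not
depend on $w$, so Lemma \ref{lem:nu} bounds $\nu(y)$. By Proposition
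\ref{prop:torus}, $\exp y=\exp(y_0)t$ with $t\in\Theta\cap T$,
$\|y_0\|\leq P\log(2|g|)$ and $\nu(y_0)=\nu(y)$. By \eqref{eq:sys} and
Proposition \ref{prop:ss}, $k\sigma=b_1\lambda$ with $b_1\in K_0S^+$ bounded and
$\lambda\in\Theta$. By Lemma \ref{lem:unip},
$(t\lambda)u(t\lambda)^{-1}=b_2\lambda'$ with $b_2\in U(\R)$ bounded and
$\lambda'\in\Theta$. Thus $wg=\exp(y_0)b_1b_2\gamma'$, where
$\gamma'=\lambda't\lambda\gamma\in\Theta\gamma$. This proves (i), with $z=-y_0$.

If $g$ is bounded then we can take $w=1$, by \eqref{eq:ell}. Put
$g_1=\exp(z)b_1^{-1}g$, which lies in $G(\R)\gamma$. Then
$\gamma'=b_2^{-1}g_1=g_1u'$ for some $u'\in U'(\R)$. Lemma \ref{lem:unip},
applied to $G'$, gives $u'=b_3\lambda''$ with $b_3$ bounded and
$\lambda''\in U'(\Z)$. The element
$\gamma'\lambda''^{-1}=\exp(z)\,b_1^{-1}gb_3$ has the required form. It lies in
$\gamma'U'(\Z)=U(\Z)\gamma'\subset\Theta\gamma$.
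\end{proof}

\begin{theorem}\label{thm:gens}
There is an absolute constant $c$ with the following property. Let $n,H\geq2$,
and let $G\subset\GL_n(\C)$ be a connected algebraic group defined over $\Q$,
whose Lie algebra is spanned by integral matrices with entries at most $H$ in
absolute value.
\begin{enumerate}
\item[(i)] If the radical of $G$ is unipotent, then $G(\Z)$ is generated by its
elements of height at most $H^{n^c}$.
\item[(ii)] In general, $G(\Z)$ is generated by those of its elements that can be
written $a_0a_1^2a_2^4\cdots a_m^{2^m}\beta$, where $m\leq n^c\log H$ and
$a_0,\ldots,a_m,\beta\in\GL_n(\Q)$ have height at most $H^{n^c}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:coset}(ii) to an arbitrary $\gamma\in G(\Z)$,
with $G'=G$ and $g=1$. The generators of $\Theta$ also have the form described
there. So $G(\Z)$ is generated by elements $\exp(z)b$ with $b$ bounded,
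$\|z\|\leq P$ and $\nu(z)\leq\log P$. If the radical is unipotent then $\ft=0$,
and we get (i). In general we take $\alpha_0$ from Lemma \ref{lem:compact}, with
$m=\lceil\log_2P\rceil$, and put $\beta=\alpha_0^{-1}\exp(z)b$. Then $\beta$ is
bounded and $\det(\alpha_0)\beta$ is integral, so $\beta$ is small.
\end{proof}

The torus $G/SU$ is the only obstacle to the bound in (i), in the following
sense.

\begin{proposition}\label{prop:finind}
Suppose that the images of the bounded elements of $G(\Z)$ generate a subgroup
of finite index in the image of $G(\Z)$ in $G/SU$. Then $G(\Z)$ is generated by
bounded elements.
\end{proposition}

\begin{proof}
Let $\zeta:G(\R)\to\fa$ be the homomorphism $h\mapsto z$ given by
\eqref{eq:dec}. It vanishes on $(SU)(\R)$. The eigenvalues of $h$ are those of
$\exp(z)k\sigma$, and the absolute values of those on $\pi_i\C^n$ have geometric
mean $\exp\chi_i(z)$. Hence $\|\zeta(h)\|\leq\log P$ if $h$ is bounded. By
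hypothesis the real span of $\zeta(G(\Z))$ has a basis consisting of images of
bounded elements of $G(\Z)$. So, after multiplying a given $\gamma\in G(\Z)$ by
a product of bounded elements of $G(\Z)$, we have $\gamma=\exp(z)k\sigma u$ with
$\|z\|\leq\log P$. Since $\Lambda(\gamma)=\pr(\g_\Z)$, we get
$\sys(o\sigma)\geq1/P$ from \eqref{eq:sys}. Now Proposition \ref{prop:ss} and
Lemma \ref{lem:unip} show, as in the proof of Proposition \ref{prop:coset}, that
$\gamma$ is a bounded matrix times a product of bounded elements of $G(\Z)$.
\end{proof}

\begin{corollary}\label{cor:units}
There is an absolute constant $c$ such that, for every finite group $\mathcal G$
of order $n\geq2$, the unit group of $\Z\mathcal G$ is generated by the units
whose coefficients are at most $2^{n^c}$ in absolute value.
\end{corollary}

\begin{proof}
Let $G$ be the unit group of $\C\mathcal G$ in the regular representation. Its
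Lie algebra is spanned by permutation matrices, so we can take $H=2$. The group
$G(\Z)$ is the unit group of $\Z\mathcal G$. The map to $G/SU$ is the reduced
norm, which on $G(\Z)$ factors through $K_1(\Z\mathcal G)$. Consider the units
$$(1+x+\cdots+x^{j-1})^{\varphi(n)}+\frac{1-j^{\varphi(n)}}{d}\,
(1+x+\cdots+x^{d-1}),$$
where $x\in\mathcal G$ has order $d$, and $0<j<d$ is prime to $d$. By a theorem
of Bass (\cite{bass}) their images generate a subgroup of finite index in
$K_1(\Z\mathcal G)$. They are bounded, so Proposition \ref{prop:finind} applies.
\end{proof}

\section{The main algorithm}\label{sect:main}

By a \emph{tensor space} we mean a finite direct sum $W$ of spaces
$(\Q^n)^{\otimes a}\otimes(\Q^{n*})^{\otimes b}$, with the natural action of
$\GL_n$. Put $N=n+\dim W$; note that $a+b\leq\log_2N$ for every summand. From now
on $P$ stands for $H^{N^c}$, and norms are the standard ones.

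Let $v,v'\in W$ have integral coordinates of absolute value at most $H$. We want
to find the $\gamma\in G(\Z)$ with $\gamma v'=v$. Let $G_v$ and $G_{v'}$ be the
identity components of the stabilizers of $v$ and $v'$ in $G$. Their Lie algebras
$\h=\{x\in\g\mid x\cdot v=0\}$ and $\h'$ are small. We apply Section
\ref{sect:gens} with $G_v$, $G_{v'}$ in place of $G$, $G'$, and with $H$ replaced
by a number $H^{N^{O(1)}}$. So in the algorithms below $\fs$, $\ft$, $\ell$ and
$\Theta$ refer to these groups. The numbers $P_1$ and $P_2$ are of the form
$H^{N^c}$, with sufficiently large absolute constants.

\begin{algorithm}[Leaving the cusp]\label{alg:cusp}
\noindent{\bf Input:} $g\in\GL_n(\R)$ with $g\h'_\R g^{-1}=\h_\R$.\\
{\bf Output:} an element $w\in S^+$, given as a word in the finite set
$$\mathcal E=\{\exp z\mid z\in\fs\text{ has height at most }P_1\}.$$
We write $\tilde\ell$ for a computed approximation with
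$\ell\leq\tilde\ell\leq2\ell$.
\begin{enumerate}
\item Set $w=1$.
\item As long as there is an $e\in\mathcal E$ with
$\tilde\ell(ewg)\geq4\tilde\ell(wg)$, replace $w$ by $ew$.
\item Return $w$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:cusp}
Algorithm \ref{alg:cusp} stops after $O(\log(P|g|))$ replacements. If
$g\in G_v(\R)\gamma$ for some $\gamma\in\GL_n(\Z)$, then its output satisfies
$\ell(wg)\geq1/P$.
\end{lemma}

\begin{proof}
Each replacement at least doubles $\ell(wg)$, so the first statement follows from
\eqref{eq:ell}. For the second, let $Q\leq P$ be such that the standard norm on
matrices and the norm coming from Proposition \ref{prop:mostow} differ by a factor
at most $Q$. Suppose that $\ell(wg)\leq1/(32Q^3)$, and write
$wg=\exp(z)k\sigma u\gamma$. Put $\tau=\log(16Q^2)$. By Lemma \ref{lem:flow} we
have $\phi_\tau(o\sigma)=o\exp(y)\sigma$, where $y\in\fp$ has length at most
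$3n^4\tau$ in the second norm. By the same lemma and \eqref{eq:sys}, the element
$e_0=\exp(kyk^{-1})$ satisfies $\ell(e_0wg)\geq16\ell(wg)$. The exponential map
has Lipschitz constant $\leq P$ on a ball of radius $\log P$. So, approximating
$kyk^{-1}$ by a small element of $\fs$, we find an $e\in\mathcal E$ for which
$ee_0^{-1}$ is so close to $1$ that $\ell(ewg)\geq8\ell(wg)$. Hence the algorithm
does not stop at $w$.
\end{proof}

\begin{algorithm}[Main algorithm]\label{alg:main}
\noindent{\bf Input:} an integral basis of the Lie algebra of a connected
algebraic group $G\subset\GL_n(\C)$, and integral vectors $v,v'$ in a tensor
space $W$, all with entries at most $H$ in absolute value.\\
{\bf Output:} a finite set of elements $\gamma\in G(\Z)$ with $\gamma v'=v$.
\begin{enumerate}
\item Compute $\h$ and $\h'$, and the decompositions of $\g$, $\h$ and $\h'$ given
by Proposition \ref{prop:levi}.
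\item Compute a finite set of real algebraic matrices that lies in
$\{g\in G(\R)\mid gv'=v\}$ and meets every connected component of it.
\item For each $g$ in this set compute $w$ by Algorithm \ref{alg:cusp}, and record
the pair $(g,w)$. If $v=v'$, record also the pair $(1,1)$.
\item For each recorded pair let $z$ run through a finite set of points that comes
within distance $1$ of every point in the ball of radius $P_2\log(2|g|)$ in
$\ft_\R$. Make a list that contains all $\gamma\in\GL_n(\Z)$ with
$|\gamma\,(\exp(z)wg)^{-1}|\leq P_2$.
\item Return the listed matrices that lie in $G(\Z)$ and satisfy $\gamma v'=v$.
\end{enumerate}
\end{algorithm}

We show that each step can be carried out in time $P$. For this we use the
following result from real algebraic geometry (\cite{bpr}, Theorem 13.22).
Consider a system of $s$ polynomial equations and strict inequalities, of degree
at most $d\geq2$ in $l$ unknowns, with integral coefficients of at most $\tau$
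digits. Then a finite set of solutions that meets every connected component of the
real solution set can be computed in time $\tau^{O(1)}(sd)^{O(l)}$. The coordinates
of these solutions are algebraic numbers of degree $d^{O(l)}$, and of absolute
value at most $\exp(\tau d^{O(l)})$. They can be approximated in time polynomial in
the size of their description and the number of digits required.

\begin{enumerate}
\item[1.] The proof of Proposition \ref{prop:levi} involves only linear algebra
and searches for small integral points.

\item[2.] We describe $G$ by such a system, with auxiliary unknowns. In this
paragraph $S$, $T$, $U$, $\xi$ and $M$ refer to $G$ itself. The unipotent elements
of $G$ form an irreducible variety that contains $1$, is closed under inversion,
and generates $SU$. So every element of $SU$ is a product of $2n^2$ of them
(cf.\ \cite{borel}, 2.2). Thus $g\in G$ if and only if
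$g=t\exp(x_1)\cdots\exp(x_{2n^2})$ with $t\in T$, $x_i\in\g_\C$ and $x_i^n=0$. To
describe $T$ we introduce unknowns for the eigenvalues $\chi_i(\xi)$, fixed by the
minimal polynomial of $\xi$ and isolating rectangles. We write $t$ as a polynomial
in $\xi$ with unknown coefficients. We require that $t$ is invertible, and that
$\chi^l(t)=1$ for all $l\in M$ of height $\leq P$; this suffices by Lemma
\ref{lem:M}. These $l$ are found by testing all candidates with the result quoted
above. We add unknowns for $g^{-1}$ and the equations $gv'=v$, and separate real
and imaginary parts. The system has $n^{O(1)}$ unknowns, and $s,d,\tau\leq P$. So
we obtain the required set in time $P$, and its elements satisfy $|g|\leq e^P$.

\item[3.] By Lemma \ref{lem:cusp} there are at most $P$ replacements. So every
real matrix in Steps 3 and 4 is a product of at most $P$ factors $h$ with
$|h|\leq e^P$. Consequently, computing with $P$ digits (for a larger $P$) changes
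the lengths of all vectors in the lattices concerned by at most one percent. The
minimum of a rational lattice of rank at most $n^2$ is found by reducing a basis
(\cite{lll}) and trying $2^{n^{O(1)}}$ combinations.

\item[4.] We need at most $P$ points $z$. Put $h=\exp(z)wg$. If
$|\gamma h^{-1}|\leq P_2$, then the rows of $\gamma h^{-1}$ have length at most
$P_2$ and form a basis of the lattice of row vectors $\Z^nh^{-1}$. This lattice
then has minimum at least $1/P_2$. So we discard $h$ if the approximate minimum is
less than $1/(2P_2)$. Otherwise the vectors of length at most $P_2$ have
coordinates $\leq P$ in a reduced basis, and we list all $n$-tuples of vectors
with such coordinates.

\item[5.] The entries of a listed matrix have at most $P$ digits. Membership in
$G$ is decided exactly, by substituting the matrix in the system of Step 2.
\end{enumerate}

\begin{theorem}[Correctness]\label{thm:alg}
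Algorithm \ref{alg:main} is deterministic and runs in time $H^{N^c}$, where
$N=n+\dim W$ and $c$ is an absolute constant. Its output is nonempty if and only
if $v$ and $v'$ lie in the same $G(\Z)$-orbit. If $v=v'$, then the output
generates the stabilizer of $v$ in $G(\Z)$. In particular, for $W=0$ it finds
generators of $G(\Z)$ in time $H^{n^c}$.
\end{theorem}

\begin{proof}
We have already bounded the running time. By Step 5, every matrix in the output
lies in $G(\Z)$ and maps $v'$ to $v$. Conversely, let $\gamma\in G(\Z)$ with
$\gamma v'=v$. Then $G_{v'}=\gamma^{-1}G_v\gamma$. The connected component of
$\gamma$ in $\{g\in G(\R)\mid gv'=v\}$ is contained in $G_v(\R)\gamma$, so Step 2
produces a matrix $g$ in this coset. By Lemma \ref{lem:cusp} and Proposition
\ref{prop:coset}(i), $\Theta\gamma$ contains an element $b\exp(z)wg$ with $b$
bounded and $\|z\|\leq P\log(2|g|)$. As $T$ is commutative, changing $z$ by at most
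$1$ only multiplies $b$ by a bounded matrix. So this element is listed in Step 4.
It is returned in Step 5, since $\Theta\subset G_v(\Z)$.

Thus the output meets $\Theta\gamma$ for every such $\gamma$. If $v=v'$, then the
pair $(1,1)$ ensures that it also contains the generators of $\Theta$. Hence it
generates the stabilizer.
\end{proof}

\begin{corollary}
The following problems over $\Z$ can be solved in deterministic exponential time:
isomorphism of tensors; isomorphism of rings with additive group $\Z^n$
(associative or not), given by their structure constants; and equivalence of
systems of forms of a given degree.
\end{corollary}

\begin{proof}
These are orbit problems in tensor spaces whose dimension is polynomial in the
length of the input, the order of the tensors being fixed. The group is $\GL_n$,
or a block diagonal product of general linear groups.
\end{proof}

\section{Certificates}\label{sect:np}

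A matrix $\gamma$ with $\gamma v'=v$ may be too long to serve as a certificate.
Here we show that a power product can be checked without being evaluated. We keep
the notation of Section \ref{sect:main}, with $G=\GL_n(\C)$.

A \emph{certificate} consists of a rational matrix $\xi$, invertible elements
$a_0,\ldots,a_m$ of $F=\Q[\xi]$, a matrix $\beta\in\GL_n(\Q)$, and a subspace
$W_0\subset W$ that contains $v$ and is stable under the $a_j$. We put
$\alpha_m=a_m$ and $\alpha_j=a_j\alpha_{j+1}^2$, but do not compute these matrices.

\begin{algorithm}[Verification]\label{alg:verify}
\noindent{\bf Input:} $v,v'\in W$ and a certificate.\\
{\bf Output:} ``accept'' or ``reject''.
\begin{enumerate}
\item Compute the restrictions of $\alpha_m,\ldots,\alpha_0$ to $W_0$ from the
recursion.
\item Compute the order $\mathcal O=\{a\in F\mid a\beta\Z^n\subset\beta\Z^n\}$.
Compute the lattices $I_m=a_m\mathcal O$ and $I_j=a_jI_{j+1}^2$ in $F$, putting
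each in Hermite normal form.
\item Accept if $\alpha_0^{-1}v=\beta v'$ and $I_0\beta\Z^n=\Z^n$; otherwise
reject.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:verify}
If Algorithm \ref{alg:verify} accepts, then $v$ and $v'$ lie in the same
$\GL_n(\Z)$-orbit. Conversely, suppose that $\gamma v'=v$ with
$\gamma\in\GL_n(\Z)$, and that $G_v(\R)\gamma$ contains a bounded matrix. Then some
certificate of length $(N\log H)^{O(1)}$ is accepted in time $(N\log H)^{O(1)}$.
\end{lemma}

\begin{proof}
We have $I_j=\alpha_j\mathcal O$, so that $I_0\beta\Z^n=\alpha_0\beta\Z^n$. Hence
the algorithm accepts if and only if $\alpha_0\beta$ lies in $\GL_n(\Z)$ and maps
$v'$ to $v$.

For the converse, by Proposition \ref{prop:coset}(ii) we may assume that
$\gamma=\exp(z)b$ has the form described there. We take $\xi$ and $F$ for the group
$G_v$ as in Section \ref{sect:levi}. As in the proof of Theorem \ref{thm:gens} we
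write $\gamma=\alpha_0\beta$, with $\alpha_j$ and $a_j$ from Lemma
\ref{lem:compact} and $\beta$ small. The algebra $F$ is the Lie algebra of its unit
group, and as such it acts on $W$. Let $A\subset\mathrm{End}(W)$ be the commutative
algebra generated by $1$ and this action, and put $W_0=Av$. Both $A$ and $W_0$ are
small, and $W_0$ is stable under the units of $F$. This gives a certificate that is
accepted. It remains to see that all intermediate results are small.

Let $F_\Z$ be the ring of integral matrices in $F$. There is a positive integer
$D\leq P$ with $DF_\Z\subset\mathcal O\subset D^{-1}F_\Z$. Both $\alpha_j$ and
$\det(\alpha_j)\alpha_j^{-1}$ lie in $F_\Z$. So
$D\det(\alpha_j)F_\Z\subset I_j\subset D^{-1}F_\Z$, and the Hermite normal form of
$I_j$ is small.

For $y\in A$ we have $\alpha_0^{-1}(yv)=y\beta v'$. So the restriction of
$\alpha_0^{-1}$ to $W_0$ is small, and its eigenvalues have absolute values between
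$1/P$ and $P$. The space $W_0\otimes\C$ is a sum of weight spaces for the unit
group of $F_\C$. Each weight $\psi$ is a product of at most $\log_2N$ factors
$\chi_i^{\pm1}$. Hence $|\psi(\alpha_j)|$ is within a factor $P$ of
$|\psi(\exp z)|^{2^{-j}}$. The case $j=0$ shows that $|\psi(\exp z)|\leq P$ for the
weights that occur in $W_0$, and therefore $|\psi(\alpha_j)|\leq P$ for all $j$. The
projections onto the weight spaces have norm $\leq P$, being sums of tensor products
of the $\pi_i$ and their transposes. So $\alpha_j$ has norm $\leq P$ on $W_0$.
Finally, the action of $\alpha_j$ on $W$ becomes integral after multiplication by
$\det(\alpha_j)^N$. So its restriction to $W_0$ is small.
\end{proof}

\begin{theorem}\label{thm:np}
The following problems lie in $\mathsf{NP}$.
\begin{enumerate}
\item[(i)] For a fixed algebraic group $G\subset\GL_n(\C)$ and a fixed
representation of $G$, both defined over $\Q$: decide whether two given rational
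vectors lie in the same $G(\Z)$-orbit.
\item[(ii)] Given $n$, $l$ and integral $n\times n$ matrices
$x_1,\ldots,x_l,y_1,\ldots,y_l$: decide whether there is a $\gamma\in\GL_n(\Z)$ with
$\gamma y_i\gamma^{-1}=x_i$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
We run Algorithm \ref{alg:verify} with a polynomial time limit. So in both cases it
suffices to arrive at the hypothesis of Lemma \ref{lem:verify}.

(i) Take a basis of a $G(\Z)$-stable lattice in the representation, and replace $G$
by its graph. This does not change $G(\Z)$, and makes the representation a summand
of the natural one. By Chevalley's theorem $G$ is the stabilizer of a line $\Q v_0$
in a tensor space. Then $G(\Z)$ is the stabilizer of $v_0\otimes v_0$ in
$\GL_n(\Z)$. We append $v_0\otimes v_0$ to both vectors and clear denominators. This
reduces the problem to the orbit problem for $\GL_n(\Z)$ in a fixed tensor space.
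The system $gv'=v$, with unknowns $g$ and $g^{-1}$, now has fixed degree, a fixed
number of unknowns, and coefficients of $O(\log H)$ digits. By the result from
\cite{bpr}, every connected component of its real solution set contains a point with
$|g|\leq H^{O(1)}$. The component of $\gamma$ lies in $G_v(\R)\gamma$.

(ii) Put $v=(x_i)$ and $v'=(y_i)$. The stabilizer of $v$ is the unit group of an
algebra, so it is a connected algebraic group. Hence $G_v(\R)\gamma$ is the set of
all invertible real solutions of the linear equations $gy_i=x_ig$. By (a) and (b) it
contains a small integral matrix, and such a matrix is bounded.
\end{proof}

\begin{remark}
In the situation of (i), let $v$ and $v'$ be vectors of height at most $H$ in the
same $G(\Z)$-orbit, and suppose that the stabilizer of $v$ in $G$ has unipotent
solvable radical. Then $z=0$ in Proposition \ref{prop:coset}(ii). So the proof gives
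a $\gamma\in G(\Z)$ with $\gamma v'=v$ and $|\gamma|\leq H^C$, where $C$ depends only
on $G$ and the representation. For $\GL_n$ acting on nondegenerate quadratic forms in
$n\geq3$ variables this is Masser's conjecture, which was proved in \cite{lm}.
\end{remark}

\end{document}
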